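\documentclass[11pt]{article}
\usepackage{url}
\usepackage{amsmath,amsfonts,amsthm,amssymb}

\newcommand{\Cr}{\operatorname{cr}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\floor}[1]{\lfloor #1\rfloor}
\newcommand{\ceil}[1]{\lceil #1\rceil}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{proposition}[theorem]{Proposition}

\title{The $k$-page crossing number of $K_n$\\ via a weighted crossing inequality}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\em $k$-page crossing number} $\nu_k(G)$ is the least number of crossings with which a graph $G$ can be drawn in a book with $k$ pages, with the vertices on the spine and every edge inside one page. A construction going back to Bla\v{z}ek and Koman (1964) draws $K_n$ in $k$ pages with
\[
Z_k(n):=\frac12\sum_{j=1}^{\floor{n/k}}(n-kj)(j-1)(n-j-1)
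\]
crossings, and it has been conjectured to be optimal. This was known for $k\le 2$, for $n\le 3k$, and in a few further small cases. In this paper we prove the conjecture in full: $\nu_k(K_n)=Z_k(n)$ for all $k$ and $n$. We also show that the optimal drawing is essentially unique when $k$ divides $n$ and $n\ge 3k$. For complete bipartite graphs we obtain
\[
\liminf_{m,n\to\infty}\frac{\nu_k(K_{m,n})}{\binom m2\binom n2}\ge\Bigl(\frac23-\frac1{6k}\Bigr)\frac1{k^2},
\]
to be compared with the known upper bound $1/k^2$. All three results come from one elementary inequality for the chords of a convex polygon.
\end{abstract}

\noindent{\bf Keywords:} book crossing number, $k$-page crossing number, complete graph, complete bipartite graph, maximum $k$-cut

\smallskip
\noindent{\bf AMS Subject Classification:} 05C10, 05C35, 05C62, 68R10

\section{Introduction}

The {\em crossing number} $\Cr(G)$ of a graph $G$ is the least number of edge crossings that a drawing of $G$ in the plane can have. We study its analogue for {\em books}, whose role in VLSI design was explored by Chung, Leighton and Rosenberg~\cite{CLR}. A book is a union of $k$ half-planes, its {\em pages}, with a common boundary line, its {\em spine}. A {\em $k$-page drawing} puts the vertices on the spine and each edge in a single page, and the {\em $k$-page crossing number} $\nu_k(G)$ is the least number of crossings in such a drawing of $G$.

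It is convenient to close the spine into a circle. A $k$-page drawing then amounts to a cyclic order of the vertices together with a colouring of the edges, drawn as chords, with $k$ colours. Only crossings between chords of equal colour are counted.

\subsection{Plane and $2$-page drawings of $K_{m,n}$ and $K_n$}

The conjectures of Zarankiewicz and of Harary and Hill assert that $\Cr(K_{m,n})$ and $\Cr(K_n)$ are equal to
\[
Z(m,n):=\Bigl\lfloor\frac m2\Bigr\rfloor\Bigl\lfloor\frac{m-1}2\Bigr\rfloor\Bigl\lfloor\frac n2\Bigr\rfloor\Bigl\lfloor\frac{n-1}2\Bigr\rfloor
\]
and
\[
Z(n):=\frac14\Bigl\lfloor\frac n2\Bigr\rfloor\Bigl\lfloor\frac{n-1}2\Bigr\rfloor\Bigl\lfloor\frac{n-2}2\Bigr\rfloor\Bigl\lfloor\frac{n-3}2\Bigr\rfloor ,
\]
respectively. Both values are attained by $2$-page drawings.

Building on a maximum cut formulation of Buchheim and Zheng~\cite{BZ}, de Klerk and Pasechnik~\cite{dKP} verified that $\nu_2(K_n)=Z(n)$ for $n\le18$ and $n\in\{20,24\}$. By semidefinite programming they also showed that $\lim_{n\to\infty}\nu_2(K_n)/Z(n)\ge0.9253$, and that $\lim_{n\to\infty}\nu_2(K_{m,n})/Z(m,n)=1$ for $m=7,8$. Soon afterwards \'Abrego, Aichholzer, Fern\'andez-Merchant, Ramos and Salazar~\cite{AAFRS} proved that $\nu_2(K_n)=Z(n)$ for every $n$, and that the optimal drawing is essentially unique for even $n$.

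Proofs of the two conjectures in the plane appeared in September 2026, in preprints of OpenAI~\cite{OAI1,OAI2}; see also the exposition~\cite{Balko}. Since $\Cr(G)\le\nu_2(G)$, they settle the $2$-page problem for both families. This inequality fails for three or more pages, and we make no use of these results.

\subsection{$k$-page drawings of $K_{m,n}$ and $K_n$}

The problem of determining $\nu_k(K_n)$ for all $k$ was raised in 1964 by Bla\v{z}ek and Koman~\cite{BK}, who pointed out that their $2$-page construction extends to more pages. Extensions were worked out by Damiani, D'Antona and Salemi~\cite{DDS} and by Shahrokhi, S\'ykora, Sz\'ekely and Vrt'o~\cite{SSSV96}. De Klerk, Pasechnik and Salazar~\cite{dKPS1} counted the crossings in the best of these drawings. Their count can be written as
\begin{equation}\label{eq:Zk}
Z_k(n):=\frac12\sum_{j=1}^{\floor{n/k}}(n-kj)(j-1)(n-j-1)
\end{equation}
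(see Section~\ref{sec:chords}), and $Z_2(n)=Z(n)$. The resulting conjecture, implicit in~\cite{BK} and stated in~\cite{dKPS1} (see also~\cite{ADFLS}), is
\begin{equation}\label{eq:conj}
\nu_k(K_n)\stackrel{?}{=}Z_k(n).
\end{equation}

For $k\ge3$, the conjecture was checked by computer in~\cite{dKPS1} for some values $n\le15$. \'Abrego, Dandurand, Fern\'andez-Merchant, Lagoda and Sapozhnikov~\cite{ADFLS} proved it for $2k<n\le3k$; for $n\le 2k$ both sides vanish. To our knowledge it has been open, even asymptotically, for every fixed $k\ge3$. The best lower bounds on $\lim_{n\to\infty}\nu_k(K_n)/Z_k(n)$ were $0.8344$ for $k=3$ and $0.7783$ for $k=4$~\cite{dKPS1}, and about $0.3246$ for large $k$~\cite{ADFLS}.

For complete bipartite graphs, de Klerk, Pasechnik and Salazar~\cite{dKPS2} showed that, when $m$ and $n$ are large in terms of $k$,
\begin{equation}\label{eq:oldbip}
\frac{1}{3(3\ceil{k/2}-1)^2}\le\frac{\nu_k(K_{m,n})}{\binom m2\binom n2}\le\frac1{k^2}.
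\end{equation}
The lower bound is about $4/(27k^2)$ for large $k$. It is inherited from a bound for drawings in several planes~\cite{SSSV07}; see~\cite{SZ} for later improvements in that setting.

\subsection{Main results}

Our first result proves (\ref{eq:conj}).

\begin{theorem}\label{thm:main}
For all positive integers $k$ and $n$,
\[
\nu_k(K_n)=Z_k(n).
\]
In particular, $\lim_{n\to\infty}\nu_k(K_n)/\binom n4=(2k-1)/k^3$.
\end{theorem}

Our second result extends the uniqueness theorem of~\cite{AAFRS} to any number of pages. Number the vertices $1,\dots,n$ around the circle. We call an edge a {\em side} if its ends are consecutive on the circle, and a {\em diagonal} otherwise. Sides cross nothing, so they may be put on any page.

\begin{theorem}\label{thm:unique}
Let $n=kr$ with integers $k\ge2$ and $r\ge3$. An assignment of the edges of $K_n$ to $k$ pages is optimal if and only if $\ZZ_n$ can be partitioned into cyclic intervals $I_1,\dots,I_k$ of size $r$ such that each diagonal $bc$ lies on the page $i$ with $b+c\in I_i$. Consequently the optimal drawing is unique, up to rotating and reflecting the circle, permuting the pages, and moving sides between pages.
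\end{theorem}

For $K_{m,n}$ we do not determine the asymptotic value. We do come within a factor of the upper bound in (\ref{eq:oldbip}) that tends to $3/2$ as $k$ grows.

\begin{theorem}\label{thm:bip}
For every positive integer $k$,
\[
\liminf_{m,n\to\infty}\frac{\nu_k(K_{m,n})}{\binom m2\binom n2}\ge\Bigl(\frac23-\frac1{6k}\Bigr)\frac1{k^2}.
\]
\end{theorem}

As in~\cite{ADFLS}, we bound the number of crossings on one page by an affine function of its edge set, and then add over the pages. In~\cite{ADFLS} all diagonals have the same weight. We give smaller weights to the short ones, and prove an inequality that is tight on every page of the conjectured drawings. The proofs are self-contained and need no computer.

\subsubsection*{Outline of this paper}

Section~\ref{sec:chords} restates the problem in terms of chords and reviews the construction behind $Z_k(n)$. The inequality for a single page is proved in Section~\ref{sec:ineq}, and Theorem~\ref{thm:main} is deduced from it in Section~\ref{sec:main}. In Section~\ref{sec:unique} we analyze the case of equality and prove Theorem~\ref{thm:unique}. Section~\ref{sec:bip} contains the proof of Theorem~\ref{thm:bip}, and Section~\ref{sec:conc} collects some consequences and open questions.

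\section{Formulating $\nu_k(K_n)$ as a partition problem for chords}\label{sec:chords}

Place the vertices $1,\dots,n$ on a circle in this order. A {\em chord} is any of the $\binom n2$ pairs of vertices, sides included. Two chords {\em cross} if their four ends are distinct and alternate around the circle. For a set $H$ of chords, let $\chi(H)$ be the number of crossing pairs in $H$.

Two edges on one page with alternating ends must meet, and straight segments create no other crossings. Therefore
\begin{equation}\label{eq:partition}
\nu_k(K_n)=\min\sum_{i=1}^k\chi(H_i),
\end{equation}
where the minimum is over all partitions of the chords into $k$ possibly empty sets $H_1,\dots,H_k$. For a general graph one partitions its edges, and also minimizes over the orders of its vertices.

For $\sigma\in\ZZ_n$, the {\em parallel class} $M_\sigma$ consists of the chords $bc$ with $b+c\equiv\sigma\pmod n$. The known construction gives each page a block of consecutive parallel classes. The upper bound in the next lemma is due to~\cite{DDS,dKPS1}; we include a short count by averaging. We write $z_+=\max\{z,0\}$.

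\begin{lemma}\label{lem:upper}
Let $k\ge2$ and $n\ge 4$. Partition $\ZZ_n$ into cyclic intervals $I_1,\dots,I_k$ of sizes $n_i\in\{\floor{n/k},\ceil{n/k}\}$. For $t\in\ZZ_n$, let $D_t$ be the drawing that puts $bc$ on page $i$ when $b+c+t\in I_i$. Then the $n$ drawings $D_t$ have $Z_k(n)$ crossings on average. In particular, $\nu_k(K_n)\le Z_k(n)$.
\end{lemma}

\begin{proof}
The ends of two crossing chords cut the circle into arcs of positive lengths $\ell_1,\ell_2,\ell_3,\ell_4$, in this order, with sum $n$. The indices of the parallel classes of the two chords are at cyclic distance
\[
j=\min\{\ell_1+\ell_3,\ \ell_2+\ell_4\}\le n/2 .
\]
Since $n_i\le\ceil{n/2}\le n-j$, the two chords share a page for exactly $\sum_i(n_i-j)_+=(n-kj)_+$ values of $t$. This is zero if $j=n/2$.

For $1\le j<n/2$ there are $n(j-1)(n-j-1)/2$ crossing pairs with the given value of $j$. Indeed, we may choose the initial vertex of the first arc, a solution of $\ell_1+\ell_3=j$, and a solution of $\ell_2+\ell_4=n-j$, and every pair arises twice. Multiplying by $(n-kj)_+/n$ and summing over $j$ gives (\ref{eq:Zk}).
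\end{proof}

In~\cite{dKPS1,ADFLS} the number $Z_k(n)$ appears as $\sum_{i=1}^kF(n_i,n)$, where
\[
F(t,n)=\frac{t(t-1)(t-2)(2n-3-t)}{24}.
\]
This agrees with (\ref{eq:Zk}), because $F(t,n)=\frac12\sum_{j=1}^t(t-j)(j-1)(n-j-1)$. To check the last identity, note that the numbers $(t-j)(j-1)$ add up to $\binom t3$ and are symmetric about $j=(t+1)/2$.

\section{A weighted crossing inequality for a single page}\label{sec:ineq}

Throughout this section $n$ and $r$ are fixed integers with $1\le r\le n-1$.

\subsection{The weight of a chord}

For an integer $z\ge0$, let $g(z)$ be the number of pairs $(i,j)$ of nonnegative integers with $z+i+j\le r-2$. Thus $g(z)=\binom{r-z}2$ for $z\le r-2$, and $g(z)=0$ otherwise; in particular $g(n-2)=0$. Standard binomial identities give
\begin{equation}\label{eq:gsums}
\sum_{z\ge0}g(z)=\binom{r+1}3,\qquad \sum_{z\ge0}(z+1)g(z)=\binom{r+2}4 .
\end{equation}

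For integers $x,y,z\ge0$, let $T(z;x,y)$ be the number of pairs counted by $g(z)$ that also satisfy $i<x$ and $j<y$. Clearly $0\le T(z;x,y)\le xy$, and inclusion--exclusion gives
\begin{equation}\label{eq:T}
T(z;x,y)=g(z)-g(z+x)-g(z+y)+g(z+x+y).
\end{equation}
If $x,y>0$, then by looking at the pairs $(x-1,y-1)$ and $(0,0)$ we see that
\begin{equation}\label{eq:Teq}
\begin{aligned}
T(z;x,y)=xy&\iff z+x+y\le r,\\
T(z;x,y)=0&\iff z\ge r-1 .
\end{aligned}
\end{equation}

Suppose that the two open arcs cut off by a chord $e$ contain $a$ and $a'$ vertices, so that $a+a'=n-2$. The {\em weight} of $e$ is
\begin{equation}\label{eq:weight}
w_r(e):=\binom r2-g(a)-g(a')=T(0;a,a').
\end{equation}
We put $w_r(H):=\sum_{e\in H}w_r(e)$ and
\[
C_r(n):=n\binom{r+1}3-3\binom{r+2}4 .
\]
Our aim is to show that $\chi(H)\ge w_r(H)-C_r(n)$ for every set $H$ of chords.

\subsection{Labelling the chords}

Fix a set $H$ of chords. To every chord $e=bc$ with $b<c$, {\em whether or not it belongs to $H$}, we attach six numbers. The first three count the vertices to the left of $b$, between $b$ and $c$, and to the right of $c$:
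\[
p=b-1,\qquad a=c-b-1,\qquad q=n-c .
\]
The other three depend on $H$:
\[
x=|\{d>c: bd\in H\}|,\qquad y=|\{d<b: dc\in H\}|,\qquad
s=\begin{cases}0&\text{if }e\in H,\\ a&\text{if }e\notin H.\end{cases}
\]
Note that $x\le q$, $y\le p$ and $p+a+q=n-2$. For $e\in H$, the counts $x$ and $y$ also occur in the matrix description of $2$-page drawings in~\cite{AAFRS}.

A crossing pair with ends $d<b<c<d'$ consists of the chords $dc$ and $bd'$. Classifying the crossing pairs by their two middle vertices, we get
\begin{equation}\label{eq:xy}
\chi(H)=\sum_e x(e)\,y(e).
\end{equation}
Here and below, $\sum_e$ runs over all $\binom n2$ chords.

The point of the number $s$ is that the values taken by $s+x$ and by $s+y$ do not depend on $H$, apart from their order.

\begin{lemma}\label{lem:perm}
For fixed $b$, as $c$ runs through $b+1,\dots,n$, the number $s(bc)+x(bc)$ takes each of the values $0,\dots,n-b-1$ exactly once. For fixed $c$, as $b$ runs through $1,\dots,c-1$, the number $s(bc)+y(bc)$ takes each of the values $0,\dots,c-2$ exactly once.
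\end{lemma}

\begin{proof}
Suppose that exactly $\delta$ of the chords $bc$ with $c>b$ lie in $H$. In order of decreasing $c$, these chords have $s+x=0,1,\dots,\delta-1$.

Now list the remaining chords $bc$ with $c>b$ in order of increasing $c$, and consider the $i$-th one. Of the $a$ vertices between $b$ and $c$, exactly $i-1$ are not joined to $b$ in $H$, and $\delta-x$ are. Hence $s+x=a+x=\delta+i-1$. These chords therefore supply the values $\delta,\dots,n-b-1$.

The second statement follows by reversing the order of the vertices.
\end{proof}

\subsection{The inequality}

We define the {\em slack} of a chord $e$ by
\begin{equation}\label{eq:slack}
\Delta(e):=\bigl(xy-T(s;x,y)\bigr)+T(s+x+y;\,q-x,\,p-y).
\end{equation}
Both summands are nonnegative.

\begin{proposition}\label{pro:page}
Every set $H$ of chords satisfies
\[
\chi(H)=w_r(H)-C_r(n)+\sum_e\Delta(e).
\]
In particular, $\chi(H)\ge w_r(H)-C_r(n)$.
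\end{proposition}

\begin{proof}
Expand both occurrences of $T$ in (\ref{eq:slack}) by (\ref{eq:T}). The terms $g(s+x+y)$ cancel, leaving
\begin{align*}
\Delta(e)=xy&-\bigl[g(s)-g(s+p+q)\bigr]\\
&+\bigl[g(s+x)-g(s+x+p)\bigr]+\bigl[g(s+y)-g(s+y+q)\bigr].
\end{align*}
We sum this over all chords. By (\ref{eq:xy}), the terms $xy$ add up to $\chi(H)$.

If $e\in H$, the first bracket is $g(0)-g(p+q)=w_r(e)+g(a)$. If $e\notin H$, it is $g(a)-g(n-2)=g(a)$. So the first brackets add up to $w_r(H)+\sum_eg(a)$.

Among the chords with a fixed left end $b$, the number $p$ is constant, and by Lemma~\ref{lem:perm} the values of $s+x$ are a rearrangement of the values of $a$. So the second brackets add up to $\sum_e\bigl(g(a)-g(a+p)\bigr)$. Fixing the right end instead, we find that the third brackets add up to $\sum_e\bigl(g(a)-g(a+q)\bigr)$. Altogether,
\[
\sum_e\Delta(e)=\chi(H)-w_r(H)+\sum_e\bigl(g(a)-g(a+p)-g(a+q)\bigr).
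\]

Let $0\le z\le n-2$. There are $n-1-z$ chords with $a=z$. As $a+p=c-2$, there are $z+1$ chords with $a+p=z$, and by symmetry there are $z+1$ chords with $a+q=z$. The last sum is thus $\sum_{z}\bigl(n-3(z+1)\bigr)g(z)$, which equals $C_r(n)$ by (\ref{eq:gsums}).
\end{proof}

Two comments on Proposition~\ref{pro:page} may be helpful.
\begin{itemize}
\item For $r=2$ it is the familiar fact that $d$ diagonals of a convex $n$-gon have at least $d-(n-3)$ crossings.
\item The numbers $\chi(H)$ and $w_r(H)$ do not depend on where the numbering of the circle starts, or on its direction, although the individual slacks do. We exploit this in Section~\ref{sec:unique}.
\end{itemize}

\section{Summing over the pages: proof of Theorem~\ref{thm:main}}\label{sec:main}

For $k=1$ we have $\nu_1(K_n)=\binom n4=F(n,n)=Z_1(n)$, and for $n\le3$ both sides of the asserted equality are zero. So let $k\ge2$ and $n\ge4$. By Lemma~\ref{lem:upper}, only the lower bound remains to be proved. It is trivial if $n<k$, since then $Z_k(n)=0$.

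Let $1\le r\le n-1$. For each $z\in\{0,\dots,n-2\}$, exactly $n$ of the open arcs cut off by chords contain $z$ vertices. Hence, by (\ref{eq:gsums}) and (\ref{eq:weight}),
\begin{equation}\label{eq:total}
\sum_ew_r(e)=\binom n2\binom r2-n\binom{r+1}3 .
\end{equation}
Given a partition $H_1,\dots,H_k$ of the chords, we apply Proposition~\ref{pro:page} to each part and add the results:
\begin{align}
\sum_{i=1}^k\chi(H_i)&\ge\binom n2\binom r2-(k+1)n\binom{r+1}3+3k\binom{r+2}4\nonumber\\
&=\sum_{j=1}^r\left[\binom n2(j-1)-(k+1)n\binom j2+3k\binom{j+1}3\right]\nonumber\\
&=\frac12\sum_{j=1}^r(n-kj)(j-1)(n-j-1).\label{eq:sum}
\end{align}
The last step uses $n(n-1)-(k+1)nj+kj(j+1)=(n-kj)(n-j-1)$.

For $r=\floor{n/k}$, the right-hand side of (\ref{eq:sum}) is $Z_k(n)$. By (\ref{eq:partition}), this proves that $\nu_k(K_n)=Z_k(n)$. The limit in the theorem follows from
\[
Z_k(n)=\sum_{i=1}^kF(n_i,n)=\frac{2k-1}{24k^3}\,n^4+O(n^3),
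\]
which holds for fixed $k$. \qed

\section{The case of equality: proof of Theorem~\ref{thm:unique}}\label{sec:unique}

In this section vertices are taken modulo $n$. We write $[u,v]=\{u,u+1,\dots,v\}$ for a cyclic interval, and a round bracket excludes the corresponding end. When a set $H$ of chords is given, $u\sim v$ means that $uv\in H$, and we then call $u$ a {\em neighbour} of $v$.

\subsection{Tight sets of chords}

Take distinct vertices $b$ and $c$, and split one of the two open arcs between them into two nonempty intervals: $X$, lying next to $c$, and $Y$, lying next to $b$. We call $(b,X;c,Y)$ a {\em frame}. Given $H$, let $x$ be the number of neighbours of $b$ in $X$, and let $y$ be the number of neighbours of $c$ in $Y$. Let $s=0$ if $b\sim c$, and otherwise let $s$ be the number of vertices on the other open arc.

If we number the vertices along the circle so that $Y$ comes first and $X$ comes last, then $x,y,s$ are the numbers attached to $bc$ in Section~\ref{sec:ineq}, and $q=|X|$, $p=|Y|$.

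We say that $H$ is {\em $r$-tight} if every frame satisfies the following two conditions.
\begin{itemize}
\item[(U)] If $x>0$ and $y>0$, then $s+x+y\le r-1$.
\item[(L)] If $x<|X|$ and $y<|Y|$, then $s+x+y\ge r-1$.
\end{itemize}
Adding sides to $H$ or deleting sides from it changes none of $x,y,s$ in any frame, so it preserves tightness. So do rotations and reflections. Passing to the complement of $H$ replaces $x$, $y$ and $s+x+y$ by $|X|-x$, $|Y|-y$ and $n-2-(s+x+y)$. Hence the complement of an $r$-tight set is $(n-r)$-tight.

\begin{lemma}\label{lem:tight}
If $n=kr$ with $k,r\ge2$, then every page of an optimal $k$-page drawing of $K_n$ is $r$-tight.
\end{lemma}

\begin{proof}
The term $j=r$ of (\ref{eq:sum}) vanishes. So an optimal drawing attains equality in (\ref{eq:sum}) both for the parameter $r$ and for the parameter $r-1$. By Proposition~\ref{pro:page}, both summands of (\ref{eq:slack}) then vanish for every page, every chord, every numbering along the circle, and both parameters. By (\ref{eq:Teq}), the vanishing of the first summand for the parameter $r-1$ gives (U), and the vanishing of the second summand for the parameter $r$ gives (L).
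\end{proof}

\subsection{Tight sets are unions of parallel classes}

In the next two claims, $H$ is $r$-tight with $3\le r\le n-3$. Moreover $i,i+1,j,j+1$ are distinct vertices such that the intervals
\[
A=(i+1,j)\qquad\text{and}\qquad B=(j+1,i)
\]
are both nonempty. These assumptions are preserved when we interchange $i$ and $j$, and when we replace $H$ by its complement and $r$ by $n-r$.

\begin{claim}\label{cla:one}
If $i\sim j+1$, then $i\sim j$ or $i+1\sim j+1$.
\end{claim}

\begin{proof}
Suppose that $i\sim j+1$, $i\not\sim j$ and $i+1\not\sim j+1$. For $v\in(i+1,j]$ consider the frame
\[
\Phi_v=\bigl(j+1,\,[i+1,v);\ i,\,[v,j]\bigr).
\]
It has $s=0$, $x<|X|$ and $y<|Y|$, so $x+y\ge r-1$ by (L).

In $\Phi_j$ we have $y=0$, so $j+1$ has a neighbour in $A$. Let $t$ be the first one. In $\Phi_t$ we have $x=0$, so $i$ has at least $r-1$ neighbours in $[t,j]$. In $\Phi_{t+1}$ we therefore have $x=1$ and $y\ge r-2>0$, and (U) gives $y=r-2$. Thus $i\sim t$, and $i$ has exactly $r-2$ neighbours in $(t,j]$.

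The frame $\bigl(i,(t,j+1];\,t,B\bigr)$ now has $x=r-1$. By (U), $t$ has no neighbour in $B$. But then the frame $\bigl(t,B\cup\{i\};\,j+1,[i+1,t)\bigr)$ has $s=0$, $x=1<|X|$ and $y=0$. As $r\ge3$, this contradicts (L).
\end{proof}

\begin{claim}\label{cla:two}
If $i\sim j+1$, then $i+1\sim j$.
\end{claim}

\begin{proof}
Suppose that $i\sim j+1$ and $i+1\not\sim j$. Apply Claim~\ref{cla:one} to $H$, and also to its complement with $i$ and $j$ interchanged. This shows that exactly one of the chords $\{i,j\}$ and $\{i+1,j+1\}$ lies in $H$. The reflection $z\mapsto i+j+1-z$ exchanges these two chords and preserves our hypotheses. So we may assume that
\begin{equation}\label{eq:config}
i\sim j,\qquad i\sim j+1,\qquad i+1\not\sim j,\qquad i+1\not\sim j+1 .
\end{equation}

Taking the complement of $H$ and reflecting it by $z\mapsto2i+1-z$ preserves (\ref{eq:config}), with $2i-j$ in place of $j$ and $n-r$ in place of $r$. This operation changes whether the diagonal $\{i-1,i+2\}$ is present. So we may also assume that $i-1\not\sim i+2$. Finally, we add all sides to $H$.

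\smallskip
{\em Step 1: the vertex $i-1$ has no neighbour in $[i+2,j+1]$.} For $v\in(i+2,i-1)$, let $x_v,y_v,s_v$ be the numbers belonging to the frame
\[
\Psi_v=\bigl(v,\,\{i,i+1\};\ i-1,\,[i+2,v)\bigr).
\]
Let $v\in\{j,j+1\}$. Then $x_v=1$ by (\ref{eq:config}), and $y_v<|Y|$ because $i-1\not\sim i+2$. By (L) and (U),
\begin{equation}\label{eq:step1}
s_v+y_v\ge r-2>0,\qquad\text{and}\qquad s_v+y_v=r-2\ \text{ if } y_v>0 .
\end{equation}
Suppose that $y_{j+1}>0$. Then $y_j>0$ or $i-1\sim j$. In the latter case $s_j=0$, so again $y_j>0$ by (\ref{eq:step1}). Hence $s_j+y_j=s_{j+1}+y_{j+1}=r-2$. This contradicts the second statement of Lemma~\ref{lem:perm}, applied to the numbering that starts at $i+2$ and to the right end $i-1$. So $y_{j+1}=0$. Now (\ref{eq:step1}) gives $s_{j+1}>0$, and so $i-1\not\sim j+1$ as well.

\smallskip
{\em Step 2: the vertex $i+1$ has a neighbour in $(j+1,i-1)$.} Let $t$ be the first neighbour of $i-1$ in $[i+2,i-2]$. It exists because $H$ contains the sides, and it lies in $(j+1,i-1)$ by Step~1. The frame $\Psi_t$ has $s_t=y_t=0$, so $x_t\le1$ would contradict (L). Hence $x_t=2$, and $t\sim i+1$.

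\smallskip
{\em Step 3: the contradiction.} For $v\in\{j,j+1\}$ consider the frame
\[
\bigl(i+1,\,(v,i-1);\ v,\,\{i-1,i\}\bigr).
\]
Both frames have $y=1$, by (\ref{eq:config}) and Step~1. They have the same value of $x$, since $i+1\not\sim j+1$, and $x>0$ by Step~2. For $v=j$ we have $s=|A|$ and $x<|X|$, so (L) gives $|A|+x+1\ge r-1$. For $v=j+1$ we have $s=|A|+1$, so (U) gives $|A|+x+2\le r-1$. These two inequalities are incompatible.
\end{proof}

\begin{lemma}\label{lem:classes}
Let $H$ be $r$-tight, where $3\le r\le n-3$. Then there is a set $S\subseteq\ZZ_n$ such that a diagonal $bc$ lies in $H$ if and only if $b+c\in S$. Moreover, $S$ contains $r$ consecutive residues.
\end{lemma}

\begin{proof}
The diagonals of a parallel class form a nested sequence. Two successive members of it have the form $\{i,j+1\}$ and $\{i+1,j\}$, with $A$ and $B$ nonempty. By Claim~\ref{cla:two}, applied also with $i$ and $j$ interchanged, either both or neither lie in $H$. This gives the set $S$.

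The set $S$ is nonempty, since otherwise a frame in which $bc$ is a side would have $s+x+y=0$, contrary to (L). Suppose that $S$ does not contain $r$ consecutive residues. Then it has a maximal run $\alpha,\dots,\alpha+L-1$ with $1\le L\le r-1$.

Consider $\sigma\in S$ and integers $p,q\ge1$ with $p+q\le n-3$ such that the congruence
\begin{equation}\label{eq:parity}
2c+p+q+1\equiv\sigma\pmod n
\end{equation}
has a solution $c$. Put $b=c+p+q+1$. Then $bc$ is a diagonal in $M_\sigma$, and the frame $\bigl(b,[c+1,c+q];\,c,[b-p,b-1]\bigr)$ has
\[
s=0,\qquad x=|S\cap[\sigma+1,\sigma+q]|,\qquad y=|S\cap[\sigma-p,\sigma-1]| .
\]
If $L\ge2$, take $(\sigma,p,q)$ to be $(\alpha,1,L)$ or $(\alpha+1,2,L-1)$. If $L=1$, take it to be $(\alpha,1,1)$ or $(\alpha,1,2)$. In either case $p+q\le r\le n-3$, and the two values of $\sigma-p-q$ differ by one, so (\ref{eq:parity}) is solvable for at least one of the two choices. Since $\alpha-1$ and $\alpha+L$ are not in $S$, the resulting frame has $x<q$, $y<p$ and $x+y\le\max\{L-1,1\}<r-1$. This contradicts (L).
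\end{proof}

\subsection{Completing the proof}

Let $n=kr$ with $k\ge2$ and $r\ge3$, so that $3\le r\le n-3$. By Lemmas~\ref{lem:tight} and~\ref{lem:classes}, the pages of an optimal drawing determine sets $S_1,\dots,S_k\subseteq\ZZ_n$, each containing $r$ consecutive residues. As $n\ge6$, every parallel class contains a diagonal, so these sets partition $\ZZ_n$. Each of them is therefore an interval of size $r$.

Conversely, the drawings $D_t$ of Lemma~\ref{lem:upper} have $Z_k(n)$ crossings on average, and by Theorem~\ref{thm:main} none has fewer. So all of them are optimal.

Finally, a partition of $\ZZ_n$ into intervals of size $r$ is determined by the common residue $\alpha$ modulo $r$ of their initial points. The rotation $z\mapsto z+1$ of the vertices sends $\alpha$ to $\alpha+2$, and the reflection $z\mapsto-z$ sends $\alpha$ to $1-\alpha$. These two maps generate a transitive group on $\ZZ_r$, which proves the uniqueness statement. \qed

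\section{Complete bipartite graphs: proof of Theorem~\ref{thm:bip}}\label{sec:bip}

We begin with the balanced case.

\begin{claim}\label{cla:bip}
For $1\le r\le 2m-1$,
\[
\nu_k(K_{m,m})\ge m^2\binom r2-\frac m2\sum_{\ell=1}^r\ell^2-k\,C_r(2m).
\]
\end{claim}

\begin{proof}
Consider a $k$-page drawing of $K_{m,m}$, with its $2m$ vertices in any cyclic order, and let $E$ be its set of edges. By Proposition~\ref{pro:page}, the drawing has at least $w_r(E)-kC_r(2m)$ crossings.

Let $e$ be an edge whose open arcs contain $a$ and $a'$ vertices. For $\ell<2m$, exactly $(\ell-a-1)_++(\ell-a'-1)_+$ cyclic intervals of $\ell$ vertices contain both ends of $e$. Summing over $\ell\le r$, we see that $g(a)+g(a')$ is the number of intervals of at most $r$ vertices that contain both ends of $e$.

There are $2m$ intervals of $\ell$ vertices, and each of them spans at most $\ell^2/4$ edges, because the graph is bipartite. So (\ref{eq:weight}) gives
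\[
w_r(E)\ge m^2\binom r2-2m\sum_{\ell=1}^r\frac{\ell^2}4 .\qedhere
\]
\end{proof}

We apply the claim with $r=\floor{m/k}$. For fixed $k$ and $m\to\infty$, it yields
\[
\nu_k(K_{m,m})\ge\Bigl(\frac1{2k^2}-\frac1{6k^3}-\frac1{3k^2}+\frac1{8k^3}\Bigr)m^4-O(m^3)=\frac{4k-1}{24k^3}\,m^4-O(m^3).
\]

Now let $n\ge m$, as we may by symmetry. Choosing $m$ of the $n$ vertices of the second class of $K_{m,n}$ gives $\binom nm$ copies of $K_{m,m}$, and any two disjoint edges lie in $\binom{n-2}{m-2}$ of them. Therefore
\[
\frac{\nu_k(K_{m,n})}{\binom m2\binom n2}\ge\frac{\nu_k(K_{m,m})}{\binom m2^2}\ge\frac{4k-1}{6k^3}-O\Bigl(\frac1m\Bigr),
\]
and Theorem~\ref{thm:bip} follows. \qed

\section{Concluding remarks}\label{sec:conc}

Let $G_n$ be the graph whose vertices are the diagonals of a convex $n$-gon, two of them being adjacent when they cross. The semidefinite programs of~\cite{dKP,dKPS1} estimate the maximum $k$-cut of $G_n$. By Theorem~\ref{thm:main}, its size is exactly $\binom n4-Z_k(n)$.

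Proposition~\ref{pro:page} also applies to an arbitrary graph $G$ with $n$ vertices and $M$ edges. No chord has weight above $\binom r2$, so by (\ref{eq:total}) any $M$ chords have total weight at least $M\binom r2-n\binom{r+1}3$. Hence
\[
\nu_k(G)\ge M\binom r2-(k+1)n\binom{r+1}3+3k\binom{r+2}4\qquad(1\le r\le n-1).
\]
Taking $r=\floor{2M/((k+1)n)}$ gives
\[
\nu_k(G)\ge\Bigl(\frac23-o(1)\Bigr)\frac{M^3}{(k+1)^2n^2}\qquad\text{as } \frac{M}{kn}\to\infty .
\]
Complete graphs show that no constant larger than $2/3$ works for all $k$. The constant $2/3$ also governs two-layer drawings, as Lepsveridze and Sol\'e-Pi~\cite{LS} recently proved by analytic methods.

Two problems remain open. The first is to describe the optimal drawings of $K_n$ when $k\ge3$ does not divide $n$. Uniqueness should not be expected, since for $k=2$ and odd $n$ there are exponentially many~\cite{AAFRS}. The second is to close the gap for $K_{m,n}$. For $k=2$ the upper bound $1/k^2$ in (\ref{eq:oldbip}) is asymptotically sharp by~\cite{OAI2}. We suspect that this is so for every $k\ge2$, but we have not been able to prove it.

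\begin{thebibliography}{99}

\bibitem{AAFRS}
B.M.~\'Abrego, O.~Aichholzer, S.~Fern\'andez-Merchant, P.~Ramos, and G.~Salazar.
The 2-page crossing number of $K_n$.
{\em Discrete Comput. Geom.} 49 (2013), 747--777.

\bibitem{ADFLS}
B.M.~\'Abrego, J.~Dandurand, S.~Fern\'andez-Merchant, E.~Lagoda, and Y.~Sapozhnikov.
Book crossing numbers of the complete graph and small local convex crossing numbers.
arXiv:1607.00131.

\bibitem{Balko}
M.~Balko.
Proof of the Harary--Hill conjecture: an exposition.
arXiv:2610.34444.

\bibitem{BK}
J.~Bla\v{z}ek and M.~Koman.
A minimal problem concerning complete plane graphs.
In {\em Theory of Graphs and its Applications}, Czechoslovak Academy of Sciences, 1964, 113--117.

\bibitem{BZ}
C.~Buchheim and L.~Zheng.
Fixed linear crossing minimization by reduction to the maximum cut problem.
In {\em COCOON 2006}, Lecture Notes in Comput. Sci. 4112, 507--516.

\bibitem{CLR}
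F.R.K.~Chung, F.T.~Leighton, and A.L.~Rosenberg.
Embedding graphs in books: a layout problem with applications to VLSI design.
{\em SIAM J. Algebraic Discrete Methods} 8 (1987), 33--58.

\bibitem{DDS}
E.~Damiani, O.~D'Antona, and P.~Salemi.
An upper bound to the crossing number of the complete graph drawn on the pages of a book.
{\em J. Combin. Inform. System Sci.} 19 (1994), 75--84.

\bibitem{dKP}
E.~de Klerk and D.V.~Pasechnik.
Improved lower bounds for the 2-page crossing numbers of $K_{m,n}$ and $K_n$ via semidefinite programming.
arXiv:1110.4824.

\bibitem{dKPS1}
E.~de Klerk, D.V.~Pasechnik, and G.~Salazar.
Improved lower bounds on book crossing numbers of complete graphs.
arXiv:1207.5701.

\bibitem{dKPS2}
E.~de Klerk, D.V.~Pasechnik, and G.~Salazar.
Book drawings of complete bipartite graphs.
arXiv:1210.2918.

\bibitem{LS}
S.~Lepsveridze and O.~Sol\'e-Pi.
On the geodesic midrange crossing constant.
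arXiv:2605.16700.

\bibitem{OAI1}
OpenAI.
The crossing number of complete graphs.
Preprint, September 23, 2026. \url{https://github.com/openai/math}.

\bibitem{OAI2}
OpenAI.
The crossing number of complete bipartite graphs.
Preprint, September 23, 2026. \url{https://github.com/openai/math}.

\bibitem{SSSV96}
F.~Shahrokhi, O.~S\'ykora, L.A.~Sz\'ekely, and I.~Vrt'o.
The book crossing number of a graph.
{\em J. Graph Theory} 21 (1996), 413--424.

\bibitem{SSSV07}
F.~Shahrokhi, O.~S\'ykora, L.A.~Sz\'ekely, and I.~Vrt'o.
On $k$-planar crossing numbers.
{\em Discrete Appl. Math.} 155 (2007), 1106--1115.

\bibitem{SZ}
A.~Shavali and H.~Zarrabi-Zadeh.
New bounds on the biplanar and $k$-planar crossing numbers.
arXiv:1911.06403.

\end{thebibliography}

\end{document}
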